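\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\vr}{\varrho}
\newcommand{\rs}{\,\llcorner\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\numberwithin{equation}{section}

\begin{document}

\title[Anisotropic flows in arbitrary codimension]
{Weak-strong uniqueness for anisotropic mean curvature flow in arbitrary codimension}
\author{Claude}
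\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the gradient flow of an anisotropic surface energy for closed oriented surfaces of any dimension and codimension. The integrand is assumed uniformly elliptic in the sense of Almgren and need not be polyconvex. We show that a weak solution coincides with the classical solution for as long as the latter exists, and we give a stability estimate. The proof uses a relative energy whose integrand may change sign. Its coercivity follows from a G\aa rding inequality for integral currents. Weak solutions exist for all time from every integral cycle, and we obtain a rate of convergence for the regularized flows that produce them. Uniqueness fails if a disc tangent to the initial surface does not minimize the frozen energy.
\end{abstract}

\maketitle

\section{Introduction}

An oriented $m$-dimensional surface $\Sigma\subset\R^n$, with a surface tension that depends on the position and on the unit tangent $m$-vector $\tau$, carries the energy
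$$
\int_\Sigma \Phi(x,\tau(x))\,d\cH^m(x).
$$
The steepest descent of this energy is the anisotropic mean curvature flow
\begin{equation}\label{flow}
A(x,\tau)\,\bar v = H_\Phi .
\end{equation}
Here $\bar v$ is the normal velocity, $H_\Phi$ is minus the $L^2$ gradient of the energy, and $A$ is a friction tensor on the normal space. Mean curvature flow is the case where $\Phi\equiv1$ and $A$ is the normal projection. For $n-m\ge2$, \eqref{flow} is a system.

The components of $\tau$ are the normalized minors of a parametrization. One calls $\Phi$ polyconvex if it extends to a convex, positively homogeneous function of these minors. The existence and regularity theory of minimizers rests on a different hypothesis, the ellipticity of Almgren \cite{Alm68}: a flat disc has less energy than any other surface with the same boundary. This is the geometric counterpart of quasiconvexity. In higher codimension the minimality of flat discs of multiplicity one does not imply polyconvexity; see Burago and Ivanov \cite[Theorem 5]{BI04} and \cite{DLY24}.

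Solutions of \eqref{flow} become singular and have to be continued in a weak sense. A weak formulation is useful only if it returns the classical solution whenever there is one. For hypersurfaces this is well understood. The comparison principle leads to the level set theory \cite{CGG91}. Relative energy methods \cite{FHLS20} give weak-strong uniqueness for the varifold solutions of Hensel and Laux \cite{HL21} in the isotropic case, and for distributional solutions with uniformly convex anisotropy by the work of Laux, Stinson and Ullrich \cite{LSU22}. We refer to \cite{ADMS26} for elliptic regularization of anisotropic flows and a recent account of the literature.

In higher codimension, Ambrosio and Soner \cite{AS97} showed that a Brakke flow \cite{Bra78} of the area functional stays inside the level set flow, and hence inside the classical solution. Such arguments rely on the sign of the first variation along the gradient of the squared distance. For a general integrand, this sign is an additional pointwise condition on $\Phi$. The pointwise conditions available for anisotropic varifolds are restrictive: the atomic condition forces polyconvexity \cite{DLY24}, and it can fail for strictly polyconvex integrands \cite{JKL26}. To our knowledge, weak-strong uniqueness for \eqref{flow} in codimension at least two has remained open, even within the class of polyconvex integrands.

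We settle this question for all $1\le m<n$, all smooth uniformly elliptic integrands and all smooth friction tensors. Our weak solutions are evolving oriented varifolds that transport a current and satisfy one global dissipation inequality, as in \cite{HL21}. We prove three statements.
\begin{itemize}
\item[(a)] A weak solution starting from a smooth closed surface equals the classical solution, with multiplicity one, for as long as the latter exists as a smooth embedded flow. It is stable under perturbations of the data (Theorem \ref{main}).
\item[(b)] A global weak solution starts from every compactly supported integral cycle (Theorem \ref{existence}).
\item[(c)] If a disc tangent to the initial surface fails to minimize the frozen energy, then (a) is false (Theorem \ref{necessity}).
\end{itemize}
Thus the sufficient condition and the necessary condition differ only in the uniformity of the ellipticity. We make no claim of uniqueness after the first singularity.

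The proof uses the relative entropy method of Dafermos and DiPerna \cite{Daf79,DiP79}. We subtract from the energy a term that is linear in the minors and therefore obeys a transport law. This device appears for polyconvex elastodynamics and its relaxation approximations in \cite{LT06,Tza14}, and for moving curves and interfaces in \cite{JS15,FHLS20}. In those works convexity makes the relative energy density nonnegative. Here it may be negative, and coercivity can hold only after integration.

For maps between Euclidean domains, this difficulty is overcome by G\aa rding inequalities; see \cite{Daf86,KS19} and, for quasiconvex gradient flows, \cite{QC26}. A current, however, need not be a graph over the classical solution, and it may have several sheets. Ellipticity gives no control on multiple sheets. We isolate one sheet by squeezing the current in small cylinders, and we control the others through the isoperimetric inequality for the multiplicity of its projection. The closest static results are the local minimality theorems of White \cite{Whi94} and of Inauen and Marchese \cite{IM18}. They depend on the regularity theory of almost minimizers, which is not needed here.

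Section \ref{secweak} sets up the weak formulation. In Section \ref{secrel} we construct the relative energy and compute its evolution, and in Section \ref{seccoer} we prove that it is coercive. The stability theorem follows in Section \ref{secstab}. In Section \ref{secreg} we apply it to a regularized flow and prove (b) and (c).

\section{The weak formulation of the anisotropic flow}\label{secweak}

\subsection{Integrands, currents and varifolds}

Let $\G$ be the manifold of unit simple $m$-vectors in $\R^n$. An \emph{integrand} is a function $\varphi(x,\xi)$ on $\R^n\times\G$, extended to all simple $\xi$ by positive homogeneity of degree one. An $m$-form $\alpha$ is identified with the integrand $\langle\alpha(x),\xi\rangle$. For a map $h$ and a vector field $X$ we set
$$
h^*\varphi(x,\xi)=\varphi\big(h(x),Dh(x)\xi\big),\qquad
L_X\varphi=\frac{d}{ds}\Big|_{s=0}(\id+sX)^*\varphi ,
$$
where $Dh$ acts on $m$-vectors in the usual way. On forms, $L_X\alpha=\iota_Xd\alpha+d\iota_X\alpha$.

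A \emph{varifold} is a finite positive Radon measure $V$ on $\R^n\times\G$. Its current is $[V](\alpha)=\int\alpha\,dV$. An integer rectifiable $m$-current $T$ defines a varifold $V_T$, and we abbreviate
$$
\int\varphi\,dT=\int\varphi\,dV_T=\int\varphi\big(x,\vec T(x)\big)\,d\|T\|(x).
$$
Its mass is $\M(T)$. A \emph{cycle} is an integer rectifiable $m$-current with compact support and no boundary. We use the standard facts on push-forwards, homotopies and slicing in \cite[4.1, 4.2]{Fed69}. In particular, for $\varphi\ge0$ and $h$ of class $C^1$,
\begin{equation}\label{subadd}
\int\varphi\,d(T+T')\le\int\varphi\,dT+\int\varphi\,dT',\qquad
\int\varphi\,d(h_\#T)\le\int h^*\varphi\,dT .
\end{equation}
The second relation is an equality, for every $\varphi$, when $h$ is a diffeomorphism.

Throughout the article we assume:
\begin{equation}\label{h0}
\parbox{0.85\textwidth}{$\Phi$ and $A$ are smooth on $\R^n\times\G$ and bounded together with all their derivatives, and $\inf\Phi>0$. The matrix $A(x,\xi)$ is symmetric, vanishes on the plane of $\xi$, and is uniformly positive definite on its orthogonal complement.}
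\tag{h$_0$}
\end{equation}
We write $|Y|_A^2=AY\cdot Y$. The ellipticity hypothesis is the following.
\begin{equation}\label{h1}
\parbox{0.85\textwidth}{There is $c_0>0$ such that, for every $a\in\R^n$, every oriented flat $m$-disc $D$ of multiplicity one, and every compactly supported integer rectifiable current $R$ with $\del R=\del D$,
$$
\int\Phi(a,\xi)\,dR-\int\Phi(a,\xi)\,dD\ \ge\ c_0\big(\M(R)-\M(D)\big).
$$}
\tag{h$_1$}
\end{equation}
Since $\M(R)\ge\M(D)$, we may decrease $c_0$, and we arrange that $\Phi\ge2c_0$ on $\R^n\times\G$. We do not assume that $\Phi$ is even.

\subsection{Classical and weak solutions}

A \emph{classical solution} is a smooth family $\Sigma_t$, $0\le t\le t_*$, of compact oriented embedded $m$-manifolds without boundary, whose normal velocity $\bar v$ satisfies
\begin{equation}\label{classical}
\int\big(A\bar v\cdot X+L_X\Phi\big)\,d\Sigma_t=0\qquad\text{for all }X\in C_c^\infty(\R^n;\R^n).
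\end{equation}
This is \eqref{flow}. We use the same symbol for $\Sigma_t$ and its current.

Ellipticity is a statement about surfaces, so the varifolds in a weak solution must be related to surfaces. The next definition plays the role that the gradient Young measure condition plays for quasiconvex energies.

\begin{definition}\label{defadm}
A varifold $V$ is \emph{admissible} if for every nonnegative $\varphi\in C_c(\R^n\times\G)$ there are cycles $T_j$ of uniformly bounded mass such that $T_j\to[V]$ weakly and
$$
\liminf_{j\to\infty}\int\varphi\,dT_j\le\int\varphi\,dV .
$$
\end{definition}

Every weak-$*$ limit of the varifolds of cycles of bounded mass is admissible. So is every $V$ such that $T=[V]$ is a cycle and $V\ge V_T$, which is the relation between varifold and current in Ilmanen's enhanced motions \cite{Ilm94}. The current of an admissible varifold has no boundary.

Fix an integer $k>\frac n2+2$. It will be convenient to allow an error of size $\eps$ in the dissipation inequality.

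\begin{definition}\label{defweak}
Let $T_0$ be a cycle and $\eps\ge0$. Consider a measurable family of varifolds $(V_t)_{t>0}$ of bounded mass, currents $(T_t)_{t>0}$, and a Borel vector field $v(t,x,\xi)\in L^2(dV_t\,dt)$ orthogonal to the plane of $\xi$. They form an \emph{$\eps$-solution} with initial datum $T_0$ if the following hold.
\begin{itemize}
\item[(i)] For a.e. $t$, $V_t$ is admissible and $[V_t]=T_t$.
\item[(ii)] For every smooth compactly supported time-dependent $m$-form $\alpha$ and every $t$,
\begin{equation}\label{transport}
T_t(\alpha(t))-T_0(\alpha(0))=\int_0^t\!\!\int\big(\del_t\alpha+\langle d\alpha,v\wedge\xi\rangle\big)\,dV_s\,ds .
\end{equation}
\item[(iii)] For every $X\in C_c^\infty([0,\infty)\times\R^n;\R^n)$ and a.e. $t$,
\begin{equation}\label{dissip}
\begin{aligned}
\int\Phi\,dV_t+\int_0^t\!\!\int\Big(\tfrac12|v|_A^2-\tfrac12|X|_A^2&-L_X\Phi\Big)\,dV_s\,ds\\
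&\le\int\Phi\,dT_0+\eps\int_0^t\|X\|_{H^k}^2\,ds .
\end{aligned}
\end{equation}
\end{itemize}
A \emph{weak solution} is a $0$-solution.
\end{definition}

For a smooth evolution, the supremum over $X$ of the terms containing $X$ on the left is $\frac12\iint|A^{-1}H_\Phi|_A^2$. Thus \eqref{dissip} with $\eps=0$ is De Giorgi's inequality for a gradient flow, and classical solutions satisfy (i)--(iii) on their interval of existence. We require neither rectifiability of $V_t$ nor a localized energy inequality. The choice $X=0$ gives
\begin{equation}\label{apriori}
\int\Phi\,dV_t+\frac12\int_0^t\!\!\int|v|_A^2\,dV_s\,ds\le\int\Phi\,dT_0\qquad\text{for a.e. }t .
\end{equation}

\section{A relative energy for currents}\label{secrel}

In Sections \ref{secrel}--\ref{secstab} we fix a classical solution $\Sigma_t$, $0\le t\le t_*$, and an open ball $\cO$ containing all the $\Sigma_t$. Constants may depend on $\Phi$, $A$, $\cO$ and this solution. They are uniform in $t$, because the family $\Sigma_t$ is smooth and $[0,t_*]$ is compact. We often omit $t$ from the notation.

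Currents are compared in the local flat seminorm
$$
\FF(S)=\sup\big\{S(\alpha):\ \alpha\text{ smooth and compactly supported in }\cO,\ |\alpha|\le1,\ |d\alpha|\le1\big\}.
$$
Weak convergence of boundaryless currents of bounded mass implies convergence in $\FF$. Indeed, by the homotopy formula, mollifying $\alpha$ at scale $\lambda$ changes $S(\alpha)$ by at most $C\lambda\M(S)$, and the mollified test forms are precompact in the uniform norm.

\subsection{Construction of the relative energy}

Let $\vr(x,t)$ be the distance from $x$ to $\Sigma_t$. Choose $r_0\le1$ so that the nearest point projection $\pi$ onto $\Sigma_t$ is smooth on a neighborhood of $\{\vr\le r_0\}$, and so that this tube lies in $\cO$. In the tube, let $\tau(x)$ be the unit tangent $m$-vector of $\Sigma_t$ at $\pi(x)$, and let
$$
\sigma(x,\xi)=|\xi-\tau(x)|
$$
be the tilt. Fix a smooth nonincreasing function $\kappa$ with $\kappa=1$ on $[0,\frac12]$ and $\kappa=0$ on $[\frac34,\infty)$. Define the excess density, for $\xi\in\G$, and an extension of the velocity by
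\begin{equation}\label{defe}
e=\kappa(\vr/r_0)\,(\vr^2+\sigma^2)+1-\kappa(\vr/r_0),\qquad
B=\kappa(\vr/r_0)\;\bar v\circ\pi .
\end{equation}
Then $0\le e\le5$, and $e$ vanishes exactly where $x\in\Sigma_t$ and $\xi=\tau(x)$.

We say that a smooth time-dependent integrand is \emph{of second order} if it vanishes, together with its first derivatives in $(x,\xi)$, on
$$
\Gamma_t=\{(x,\lambda\tau(x)):\ x\in\Sigma_t,\ \lambda>0\}
$$
for every $t$. Derivatives in $\xi$ are taken along the cone of nonzero simple $m$-vectors. By Taylor's formula, an integrand of second order that is bounded on $\R^n\times\G$ is bounded there by $Ce$.

Extend $\Phi$ to a smooth positively homogeneous function of all nonzero $m$-vectors. In the tube, define
\begin{equation}\label{defg}
\omega(x)=D_\xi\Phi(x,\tau(x)),\qquad g=\Phi-\omega .
\end{equation}
By Euler's identity, $g(x,\cdot)$ and its first derivatives vanish at $\xi=\tau(x)$. Hence $|g|\le C\sigma^2$ on $\G$, and $g$ is of second order.

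The form $\omega$ has to be cut off, and we first separate an exact part from it. The retraction of the tube along normal segments gives a homotopy operator $\cK$ with
\begin{equation}\label{homotopy}
\alpha=\pi^*\alpha+d\cK\alpha+\cK d\alpha,\qquad |\cK\alpha|\le C\vr\,\sup|\alpha| ,
\end{equation}
for forms $\alpha$ on the tube. Put $\gamma=\cK\omega$ and $\omega'=\omega-d\gamma$. Then
\begin{equation}\label{gamma}
|\gamma|+|\omega'-\pi^*\omega|\le C\vr .
\end{equation}
Let $w(\vr)$ be a smooth function of $\vr^2$ with $w(0)=0$ and $w=1$ for $\vr\ge r_0/2$. It will be specified in Section \ref{seccoer}. Set
\begin{equation}\label{defOmega}
\Omega=(1-w)\,\omega'+d\big(\kappa(\vr/r_0)\gamma\big),\qquad f=\Phi-\Omega .
\end{equation}
The form $\Omega$ is smooth and compactly supported in $\cO$. Near $\Sigma_t$ we have $f=g+w\omega'$, so $f$ is of second order. The relative energy of an $\eps$-solution is
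$$
E(t)=\int f\,dV_t=\int\Phi\,dV_t-T_t(\Omega),\qquad E(0)=\int f\,dT_0 .
$$

\subsection{The relative energy inequality}

The evolution of $E$ is computed without using ellipticity.

\begin{lemma}\label{lemrel}
Every $\eps$-solution satisfies, for a.e. $t\in(0,t_*)$,
\begin{equation}\label{relineq}
E(t)+\frac14\int_0^t\!\!\int|v-B|_A^2\,dV_s\,ds\le E(0)+C\eps+C\int_0^t\!\!\int e\,dV_s\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Take $X=B$ in \eqref{dissip} and subtract \eqref{transport} with $\alpha=\Omega$. This gives
$$
E(t)-E(0)\le C\eps+\int_0^t\!\!\int\Big(-\tfrac12|v|_A^2+\tfrac12|B|_A^2+L_B\Phi-\del_t\Omega-\langle d\Omega,v\wedge\xi\rangle\Big)\,dV_s\,ds .
$$
We have $L_B\Phi-\del_t\Omega=(\del_t+L_B)f+L_B\Omega$. Since $[V_s]$ has no boundary, $L_B\Omega$ may be replaced by $\langle d\Omega,B\wedge\xi\rangle$ under the integral. Define the vector $q(t,x,\xi)$ by
$$
q\cdot Y=\langle d\Omega,Y\wedge\xi\rangle+AB\cdot Y\qquad\text{for all }Y\in\R^n .
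$$
Completing the square, we obtain
\begin{equation}\label{square}
E(t)-E(0)\le C\eps+\int_0^t\!\!\int\Big((\del_t+L_B)f-\tfrac12|v-B|_A^2-q\cdot(v-B)\Big)\,dV_s\,ds .
\end{equation}

Let $h_\lambda$ be the flow of $B$ from time $t$ to time $t+\lambda$. It maps $\Sigma_t$ onto $\Sigma_{t+\lambda}$, so $(h_\lambda,Dh_\lambda)$ maps $\Gamma_t$ onto $\Gamma_{t+\lambda}$. Therefore $h_\lambda^*f(t+\lambda)$ and its first derivatives vanish on $\Gamma_t$ for every $\lambda$. Differentiation in $\lambda$ shows that $(\del_t+L_B)f$ is of second order. Hence
$$
|(\del_t+L_B)f|\le Ce .
$$

Next, $L_Xf=0$ on $\Gamma_t$ for every vector field $X$. By Stokes' theorem and \eqref{classical},
$$
\int q\cdot X\,d\Sigma_t=\int\big(L_X\Omega+A\bar v\cdot X\big)\,d\Sigma_t=\int\big(L_X\Phi+A\bar v\cdot X\big)\,d\Sigma_t=0 .
$$
So $q$ vanishes wherever $e$ does, and $|q|^2\le Ce$. Moreover $q$ is orthogonal to the plane of $\xi$, and $A$ is positive definite on the orthogonal complement. It follows that
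$$
|q\cdot(v-B)|\le C\sqrt e\,|v-B|_A\le\tfrac14|v-B|_A^2+Ce .
$$
Inserting these bounds in \eqref{square} gives \eqref{relineq}.
\end{proof}

\begin{remark}
Suppose that the extension of $\Phi$ can be chosen with $\Phi-c_0|\xi|$ convex. Then $g\ge\frac{c_0}2\sigma^2$ pointwise. With the simpler choice $\Omega=(1-w)\omega$, where $c\min\{\vr^2,1\}\le w\le1$, one has $f=(1-w)g+w\Phi\ge c'e$, and Gronwall's inequality applies at once. Under \eqref{h1} no such pointwise bound is available.
\end{remark}

\section{Coercivity of the relative energy}\label{seccoer}

In this section $t$ is fixed and $\Sigma=\Sigma_t$.

\subsection{The multiplicity of the projection}

For a cycle $T$ and $0<s<r_0$, define $\theta_s\in L^1(\Sigma;\mathbb Z)$ by
$$
\pi_\#\big(T\rs\{\vr<s\}\big)=\theta_s\,\Sigma .
$$
We write $\|\cdot\|_1$ for the norm of $L^1(\Sigma)$. The first lemma shows that, near $\Sigma$ in the flat sense, a defect of multiplicity is much smaller than the mass needed to produce it.

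\begin{lemma}\label{lemtheta}
Let $0<r_1<r_2<r_0$ and $\eta>0$. There is $\delta>0$ such that every cycle with $\FF(T-\Sigma)\le\delta$ satisfies
$$
\int_{r_1}^{r_2}\|\theta_s-1\|_1\,ds\le\eta\,\mu,\qquad\text{where }\mu=\|T\|\{r_1\le\vr<r_2\}.
$$
\end{lemma}

\begin{proof}
Constants may depend on $r_1,r_2$. The definition of $\theta_s$ and the slicing inequality give
\begin{equation}\label{slice}
\|\theta_s-\theta_{s'}\|_1\le C\mu\quad\text{for }s,s'\in(r_1,r_2),\qquad
\int_{r_1}^{r_2}|D\theta_s|(\Sigma)\,ds\le C\mu .
\end{equation}
Let $u\in C_c^\infty((r_1,r_2)\times\Sigma)$ with $|u|\le1$, and consider
$$
\alpha(x)=\Big(\int_{\vr(x)}^{\infty}u(s,\pi(x))\,ds\Big)\,\pi^*\vol_\Sigma .
$$
This form is smooth and supported in the tube. As $\vol_\Sigma$ has top degree on $\Sigma$, we have $d\alpha=-u(\vr,\pi)\,d\vr\wedge\pi^*\vol_\Sigma$. Thus $|\alpha|+|d\alpha|\le C$. Also $(T-\Sigma)(\alpha)=\int\!\int_\Sigma u\,(\theta_s-1)\,d\cH^m ds$. Taking the supremum over $u$,
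\begin{equation}\label{flattheta}
\int_{r_1}^{r_2}\|\theta_s-1\|_1\,ds\le C\delta .
\end{equation}
If $\mu\ge\sqrt\delta$, the right side is at most $C\sqrt\delta\,\mu$, and we are done for small $\delta$.

Suppose that $\mu<\sqrt\delta$. By \eqref{slice} and \eqref{flattheta}, $\|\theta_s-1\|_1\le C\sqrt\delta$ for every $s\in(r_1,r_2)$. Since $\theta_s$ has integer values, the set $\{\theta_s\ne1\}$ has measure at most $C\sqrt\delta$. For small $\delta$ it covers less than half of each component of $\Sigma$. H\"older's inequality and the Sobolev inequality on $\Sigma$ then give, for a.e. $s$,
$$
\|\theta_s-1\|_1\le\cH^m(\{\theta_s\ne1\})^{1/m}\,\|\theta_s-1\|_{L^{m/(m-1)}}\le C\delta^{1/(2m)}\,|D\theta_s|(\Sigma).
$$
For $m=1$ the middle norm is that of $L^\infty$. Integrate in $s$ and use \eqref{slice}.
\end{proof}

\subsection{A G\aa rding inequality in thin tubes}

We use the following charts. Given $a\in\Sigma$, choose Euclidean coordinates $(y,z)\in\R^m\times\R^{n-m}$ in which $a=0$ and $\tau(a)=\tau_0$, the standard orientation of $\R^m\times\{0\}$. Let $\psi(y)$ parametrize $\Sigma$ near $a$ as a graph over this plane. Let $\nu_j(y)$ be an orthonormal normal frame that agrees at $y=0$ with the coordinate vectors. Put
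\begin{equation}\label{chart}
\Psi(y,z)=\psi(y)+\sum_j z_j\nu_j(y).
\end{equation}
Then $D\Psi(0)=I$, $\vr\circ\Psi=|z|$ and $\pi\circ\Psi=\psi(y)$. These charts can be chosen on a ball of fixed radius, with derivatives bounded uniformly in $a$ and $t$.

\begin{lemma}\label{lemgarding}
Assume \eqref{h1}. There are $s_0\in(0,r_0)$ and $K>0$ such that, for every cycle $T$ and every $s\in(0,s_0]$,
\begin{equation}\label{garding}
\begin{aligned}
\int_{\{\vr<s\}}g\,dT\ \ge\ &\frac{c_0}4\int_{\{\vr<s\}}\sigma^2\,dT-K\int_{\{\vr<s\}}\vr^2\,dT\\
&-K\,\|T\|\{\tfrac s2\le\vr<s\}-K\,\|\theta_s-1\|_1 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Put
$$
\Phi'=\Phi-c_0|\xi|\ge0,\qquad g'=g-c_0\big(|\xi|-\tau\cdot\xi\big).
$$
On $\G$ we have $g'=g-\frac{c_0}2\sigma^2$ and $|g'|\le C\sigma^2$, and $g'$ is of second order. Let $\ell>0$ be small and let $s\le\ell^2$. The constants $C$ in this proof are independent of $a$, $\ell$, $s$ and $T$.

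\smallskip
\emph{Step 1: freezing the integrand.}
Fix $a\in\Sigma$ and the chart \eqref{chart}. Let
$$
Z=\{|y|<\ell,\ |z|<s\},\qquad D_a=\psi(\{|y|<\ell\}),\qquad L_a=\psi(\{\ell-\ell^2<|y|<\ell\}).
$$
Then $\Psi(Z)=\{\vr<s\}\cap\pi^{-1}(D_a)$. Put $\tilde g=\Psi^*g'$ and $g_a(\xi)=g'(a,\xi)=\tilde g(0,0,\xi)$.

The function $\tilde g$ and its first derivatives vanish on $\{z=0,\ \xi=\tau_0\}$, for all $y$. Consequently, for $\xi\in\G$,
$$
|\del_y\tilde g(y,0,\xi)|\le C|\xi-\tau_0|^2,\qquad |\del_z\tilde g(y,z,\xi)|\le C\big(|z|+|\xi-\tau_0|\big).
$$
Therefore
\begin{equation}\label{freeze}
|\tilde g(y,z,\xi)-g_a(\xi)|\le C\ell\,|\xi-\tau_0|^2+C\ell^{-1}|z|^2\qquad\text{on }Z\times\G .
\end{equation}
By homogeneity we also have
\begin{equation}\label{quad}
|g_a(\xi')|\le C|\xi'|\,|\xi'-\tau_0|^2\qquad\text{for every simple }m\text{-vector }\xi' .
\end{equation}

\smallskip
\emph{Step 2: a competitor for the flat disc.}
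Let $U=(\Psi^{-1})_\#(T\rs\Psi(Z))$. Its boundary is supported in $\del Z$. Let $p(y,z)=(y,0)$, and let $D$ be the disc $\{|y|<\ell\}\times\{0\}$ oriented by $\tau_0$. Then $p_\#U=(\theta_s\circ\psi)D$.

Choose a smooth $\zeta(y)\in[0,1]$ with $\zeta=1$ for $|y|\le\ell-\ell^2$, $\zeta=0$ for $|y|\ge\ell-\ell^2/2$, and $|\nabla\zeta|\le C\ell^{-2}$. Define
$$
F(y,z)=\big(y,\ \zeta(y)\,\kappa(|z|/s)\,z\big).
$$
Since $s\le\ell^2$, we have $|DF|\le C$ on $Z$. Since $F=p$ near $\del Z$, we have $\del F_\#U=\del p_\#U$. Hence
$$
R=F_\#U+(D-p_\#U)
$$
is an integer rectifiable current with $\del R=\del D$.

The constant form $\alpha(\xi)=\langle\omega(a),\xi\rangle-c_0\,\tau_0\cdot\xi$ satisfies $g_a=\Phi'(a,\cdot)-\alpha$. It is exact, so $R(\alpha)=D(\alpha)=\int\Phi'(a,\xi)\,dD$. Thus \eqref{h1} says that $\int\Phi'(a,\xi)\,dR\ge R(\alpha)$. We apply \eqref{subadd} to the nonnegative integrand $\Phi'(a,\cdot)$, and use that $R(\alpha)$ is linear in $R$. This yields
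\begin{equation}\label{local1}
0\le\int g_a(DF\,\xi)\,dU+C\int_{D_a}|\theta_s-1|\,d\cH^m .
\end{equation}

We compare $g_a(DF\xi)$ with $g_a(\xi)$ in three regions.
\begin{itemize}
\item Where $|z|\ge s/2$, both are bounded by $C$.
\item Where $|z|<s/2$ and $|y|\le\ell-\ell^2$, they are equal.
\item Where $|z|<s/2$ and $|y|>\ell-\ell^2$, we have $|DF\tau_0-\tau_0|\le C\ell^{-2}|z|$. By \eqref{quad}, both are bounded by $C(|\xi-\tau_0|^2+\ell^{-4}|z|^2)$.
\end{itemize}
Next we replace $g_a$ by $\tilde g$ using \eqref{freeze}, and return to the variable $x$. Under $\Psi$ the measures $\|U\|$ and $\|T\|\rs\Psi(Z)$ are comparable, and $|\vec U-\tau_0|\le C(\sigma+\vr)$. Moreover $\int\tilde g\,dU=\int_{\Psi(Z)}g'\,dT$. Thus \eqref{local1} becomes
\begin{equation}\label{local2}
\begin{aligned}
0\le{}&\int_{\{\vr<s\}}\mathbf 1_{D_a}(\pi)\Big(g'+C\ell\sigma^2+C\ell^{-4}\vr^2+C\mathbf 1_{\{\vr\ge s/2\}}\Big)\,dT\\
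&+C\int_{\{\vr<s\}}\mathbf 1_{L_a}(\pi)\,\sigma^2\,dT+C\int_{D_a}|\theta_s-1|\,d\cH^m .
\end{aligned}
\end{equation}

\smallskip
\emph{Step 3: averaging over the center.}
For $|y|<\ell$ we have $|y|\le|\psi(y)-a|\le|y|+C\ell^3$. Also, a ball of small radius $r$ centered on $\Sigma$ meets $\Sigma$ in a set of measure $b_mr^m(1+O(r^2))$, where $b_m$ is the volume of the unit $m$-ball. Hence, uniformly in $x\in\Sigma$,
$$
\cH^m\{a\in\Sigma:\ x\in D_a\}=b_m\ell^m(1+O(\ell)),\qquad
\cH^m\{a\in\Sigma:\ x\in L_a\}\le C\ell^{m+1}.
$$
Integrate \eqref{local2} over $a\in\Sigma$ and divide by $b_m\ell^m$. Since $|g'|\le C\sigma^2$, we get
$$
0\le\int_{\{\vr<s\}}\big(g'+C\ell\sigma^2+C\ell^{-4}\vr^2\big)\,dT+C\,\|T\|\{\tfrac s2\le\vr<s\}+C\|\theta_s-1\|_1 .
$$
Fix $\ell$ with $C\ell\le c_0/4$ and take $s_0=\ell^2$. This proves \eqref{garding}.
\end{proof}

\subsection{The choice of the weight}

The three negative terms in \eqref{garding} are absorbed in different ways. The weight $w$ grows steeply near $\Sigma$, which absorbs the first. It is then constant over many dyadic scales, which absorbs the second. Lemma \ref{lemtheta} absorbs the third.

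\begin{proposition}\label{propcoer}
Assume \eqref{h1}. There are a weight $w$ and constants $c_1,\delta,C>0$, all independent of $t$, such that every admissible varifold $V$ with $\FF([V]-\Sigma)<\delta$ satisfies
\begin{align}
c_1\int e\,dV&\le\int f\,dV,\label{coer}\\
\FF([V]-\Sigma)&\le C\int\min\{\vr,1\}\,dV.\label{flatest}
\end{align}
\end{proposition}

\begin{proof}
Let $\beta\in(0,1)$ and $0<2s_1<s_2\le s_0/4$. These parameters will be chosen in the order $\beta$, $s_2$, $s_1$, and $\delta$ will be chosen last. Take for $w$ a smooth nondecreasing function of $\vr^2$ such that $w(0)=0$ and
\begin{equation}\label{weight}
\beta\min\{1,\vr/s_1\}^2\le w\le\beta\quad\text{on }[0,s_2],\qquad w=1\quad\text{on }[2s_2,\infty).
\end{equation}
Thus $w=\beta$ on $[s_1,s_2]$, and $w\ge\beta\vr^2/s_2^2$ on $[0,s_2]$. Fix $\vartheta\in C_c(\R^n;[0,1])$ with $\vartheta=1$ on $\cO$. We first treat a cycle $T$ with $\FF(T-\Sigma)\le\delta$, and we write
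$$
\mu=\|T\|\{s_1\le\vr<2s_2\}.
$$
In Steps 1 and 2, the constants $C$ and $K'$ do not depend on $\beta$, $s_1$, $s_2$.

\smallskip
\emph{Step 1: splitting at a radius $s\in[2s_1,s_2]$.}
As $T$ has no boundary, the exact term in \eqref{defOmega} may be replaced by $d(\kappa(\vr/s)\gamma)$ without changing $T(\Omega)$. This form equals $d\gamma$ for $\vr<s/2$ and vanishes for $\vr\ge s$. By \eqref{gamma} it is bounded by $C$ in between. Therefore
\begin{equation}\label{split}
\begin{aligned}
\int\vartheta\Phi\,dT-T(\Omega)\ge{}&\int_{\{\vr<s\}}(g+w\omega')\,dT+\int_{\{\vr\ge s\}}\big(\vartheta\Phi-(1-w)\omega'\big)\,dT\\
&-C\,\|T\|\{\tfrac s2\le\vr<s\}.
\end{aligned}
\end{equation}

Consider the first integral. By \eqref{gamma}, $\langle\omega',\tau\rangle\ge2c_0-C\vr$. If $s_2$ is small, it follows that $\langle\omega',\xi\rangle\ge c_0-C\sigma^2$ for $\vr\le s_2$ and $\xi\in\G$. Hence $w\omega'\ge c_0w-C\beta\sigma^2$ there. Fix $\beta$ with $C\beta\le c_0/8$. Then require $Ks_2^2\le c_0\beta/2$, so that $K\vr^2\le c_0w/2$ on $[0,s_2]$. By Lemma \ref{lemgarding}, the first integral in \eqref{split} is at least
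$$
\int_{\{\vr<s\}}\Big(\frac{c_0}8\sigma^2+\frac{c_0}2w\Big)\,dT-K\,\|T\|\{\tfrac s2\le\vr<s\}-K\|\theta_s-1\|_1 .
$$

Consider the second integral. Fix $s_2$ so small that, in addition, $|\omega'-\pi^*\omega|\le c_0$ for $\vr\le2s_2$. Then
$$
\vartheta\Phi-(1-w)\omega'\ge c_0\vartheta-(1-w)\pi^*\omega .
$$
For $\vr\ge s$ we have $1-w(\vr)=\int_{s_2}^{2s_2}w'(r)\mathbf 1_{\{\vr<r\}}\,dr$, where $w'$ is the derivative with respect to the distance. Hence
\begin{align*}
\Big|\int_{\{\vr\ge s\}}(1-w)\pi^*\omega\,dT\Big|
&=\Big|\int_{s_2}^{2s_2}w'(r)\int_\Sigma(\theta_r-\theta_s)\langle\omega,\tau\rangle\,d\cH^m\,dr\Big|\\
&\le C\|\theta_s-1\|_1+C\int_{s_2}^{2s_2}w'(r)\|\theta_r-1\|_1\,dr .
\end{align*}

By \eqref{weight}, the positive terms obtained so far satisfy
$$
\int_{\{\vr<s\}}\Big(\frac{c_0}8\sigma^2+\frac{c_0}2w\Big)\,dT+c_0\int_{\{\vr\ge s\}}\vartheta\,dT\ge c_1\Big(\int\vartheta e\,dT+\mu\Big),
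\qquad c_1=\frac{c_0\beta}{10}.
$$
Note that $c_1$ does not depend on $s_1$. Altogether,
\begin{equation}\label{before}
\begin{aligned}
\int\vartheta(\Phi-c_1e)\,dT-T(\Omega)\ge{}&c_1\mu-K'\,\|T\|\{\tfrac s2\le\vr<s\}\\
&-K'\|\theta_s-1\|_1-K'\int_{s_2}^{2s_2}w'(r)\|\theta_r-1\|_1\,dr .
\end{aligned}
\end{equation}

\smallskip
\emph{Step 2: averaging over the radius.}
Average \eqref{before} over $s\in[2s_1,s_2]$ with respect to the probability measure $ds/(Ns)$, where $N=\log\frac{s_2}{2s_1}$. By Fubini's theorem, the average of $\|T\|\{\frac s2\le\vr<s\}$ is at most $\mu\log2/N$. Fix $s_1$ so small that $K'\log2/N\le c_1/2$, and fix $w$.

The average of the last two terms is now bounded in absolute value by a fixed multiple of $\int_{s_1}^{2s_2}\|\theta_r-1\|_1\,dr$. By Lemma \ref{lemtheta} it is at most $c_1\mu/2$ once $\delta$ is small. We conclude that
\begin{equation}\label{cyclecoer}
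T(\Omega)\le\int\vartheta(\Phi-c_1e)\,dT .
\end{equation}
We may also suppose that $\delta$ is small enough to have $\int_{s_1}^{2s_2}\|\theta_r-1\|_1\,dr\le\mu$.

\smallskip
\emph{Step 3: the flat distance.}
Let $\alpha$ be a test form in the definition of $\FF$, and let $\kappa_*=\kappa(\vr/s_2)$. By \eqref{homotopy} and $\del T=0$,
$$
(T-\Sigma)(\alpha)=T\big((1-\kappa_*)\alpha\big)+T\big(\kappa_*\cK d\alpha-d\kappa_*\wedge\cK\alpha\big)+\big[T(\kappa_*\pi^*\alpha)-\Sigma(\alpha)\big].
$$
The first two forms are bounded by $C\vartheta\min\{\vr,1\}$. The bracket equals
$$
-\int_{s_2/2}^{s_2}\frac{\kappa'(r/s_2)}{s_2}\int_\Sigma(\theta_r-1)\langle\alpha,\tau\rangle\,d\cH^m\,dr ,
$$
which is bounded by $C\mu$. Since $\mu\le s_1^{-1}\int\vartheta\min\{\vr,1\}\,dT$, we obtain
\begin{equation}\label{cycleflat}
\FF(T-\Sigma)\le C\int\vartheta\min\{\vr,1\}\,dT .
\end{equation}

\smallskip
\emph{Step 4: admissible varifolds.}
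Since $e\le5$ and $\Phi\ge2c_0$, we have $\Phi-c_1e\ge0$. Apply Definition \ref{defadm} with $\varphi=\vartheta(\Phi-c_1e)$. The resulting cycles converge to $[V]$ in $\FF$, so \eqref{cyclecoer} holds for all but finitely many of them. In the limit,
$$
[V](\Omega)\le\int\vartheta(\Phi-c_1e)\,dV\le\int(\Phi-c_1e)\,dV ,
$$
which is \eqref{coer}. In the same way, \eqref{flatest} follows from \eqref{cycleflat} with $\varphi=\vartheta\min\{\vr,1\}$.
\end{proof}

\section{Stability theorem}\label{secstab}

We now combine Lemma \ref{lemrel} with Proposition \ref{propcoer}.

\begin{theorem}\label{main}
Let $1\le m<n$, and assume \eqref{h0} and \eqref{h1}. Let $\Sigma_t$, $0\le t\le t_*$, be a classical solution contained in an open ball $\cO$, and let $e$ and $B$ be given by \eqref{defe}. There are constants $\Delta_0,C>0$ with the following property. If $(V_t,T_t,v)$ is an $\eps$-solution with initial cycle $T_0$, and
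$$
\Delta:=\Big(\int\Phi\,dT_0-\int\Phi\,d\Sigma_0\Big)_++\FF(T_0-\Sigma_0)+\eps\ \le\ \Delta_0 ,
$$
then
\begin{gather}
\operatorname*{ess\,sup}_{0<t<t_*}\int e\,dV_t+\int_0^{t_*}\!\!\int|v-B|_A^2\,dV_t\,dt\le C\Delta,\label{stab1}\\
\sup_{0\le t\le t_*}\FF(T_t-\Sigma_t)\le C\sqrt\Delta.\label{stab2}
\end{gather}
In particular, every weak solution with $T_0=\Sigma_0$ satisfies $T_t=\Sigma_t$ for all $t\in[0,t_*]$. For a.e. such $t$, it satisfies $V_t=V_{\Sigma_t}$ and $v=\bar v$ almost everywhere on $\Sigma_t$.
\end{theorem}

\begin{proof}
Take $w$, $c_1$ and $\delta$ from Proposition \ref{propcoer}, and let $\Delta_0<\min\{1,\delta\}$. By \eqref{apriori}, the masses of the $V_t$ and the $L^2$ norm of $v$ are bounded by a fixed constant. By \eqref{transport} and the Cauchy--Schwarz inequality,
$$
\FF(T_t-T_{t'})\le C|t-t'|^{1/2}.
$$
So $t\mapsto\FF(T_t-\Sigma_t)$ is continuous. Let $t_1\in(0,t_*]$ be the largest time such that this function is less than $\delta$ on $[0,t_1)$.

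Since $\int f\,d\Sigma_0=0$,
$$
E(0)=\int\Phi\,dT_0-\int\Phi\,d\Sigma_0-(T_0-\Sigma_0)(\Omega(0))\le C\Delta .
$$
For a.e. $t<t_1$, the inequalities \eqref{relineq} and \eqref{coer} give
$$
c_1\int e\,dV_t+\frac14\int_0^t\!\!\int|v-B|_A^2\,dV_s\,ds\le C\Delta+C\int_0^t\!\!\int e\,dV_s\,ds .
$$
Gronwall's inequality yields \eqref{stab1} on $(0,t_1)$, with a constant independent of $t_1$.

We have $\min\{\vr,1\}\le C\sqrt e$. Hence \eqref{flatest} and the mass bound give $\FF(T_t-\Sigma_t)\le C\sqrt\Delta$ for a.e. $t<t_1$, and by continuity for all $t\le t_1$. Choose $\Delta_0$ so that $C\sqrt{\Delta_0}<\delta$. Then the maximality of $t_1$ forces $t_1=t_*$. This proves \eqref{stab1} and \eqref{stab2}.

Suppose that $\Delta=0$. For a.e. $t$, the varifold $V_t$ is concentrated on $\{(x,\tau(x)):x\in\Sigma_t\}$, and its current equals $\Sigma_t$ in $\cO$. A varifold concentrated on this set is determined by its current, so $V_t=V_{\Sigma_t}$. By \eqref{transport}, $T_t$ is weakly continuous, so $T_t=\Sigma_t$ for every $t\le t_*$. Finally, $v$ and $B=\bar v$ are both normal on $\Sigma_t$, so $|v-B|_A=0$ implies $v=\bar v$.
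\end{proof}

\section{A regularized flow and its limits}\label{secreg}

We apply the theorem to an approximation that moves the initial cycle by diffeomorphisms of $\R^n$. Moving a surface by a smoothed curvature goes back to Brakke \cite{Bra78}; see also \cite{KT17}. We smooth by adding a Sobolev norm of the ambient velocity to the dissipation, which keeps an exact energy identity. The two lemmas of this section use only \eqref{h0}.

\subsection{The regularized flow}

Recall that $H^k=H^k(\R^n;\R^n)$ embeds in $C_b^2$. For a varifold $W$ and $\eps>0$, the Lax--Milgram lemma gives a unique $X=X_\eps[W]\in H^k$ such that
\begin{equation}\label{reg}
\eps(X,Y)_{H^k}+\int\big(AX\cdot Y+L_Y\Phi\big)\,dW=0\qquad\text{for all }Y\in H^k .
\end{equation}

\begin{lemma}\label{lemreg}
For every cycle $T_0$ and every $\eps>0$ there are $C^1$ diffeomorphisms $h_t$, $t\ge0$, with $h_0=\id$, such that
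$$
\del_th_t=X_t^\eps\circ h_t,\qquad X_t^\eps=X_\eps[V_{T_t^\eps}],\qquad T_t^\eps=(h_t)_\#T_0 .
$$
They satisfy
\begin{equation}\label{regenergy}
\int\Phi\,dT_t^\eps+\int_0^t\Big(\int|X_s^\eps|_A^2\,dT_s^\eps+\eps\|X_s^\eps\|_{H^k}^2\Big)\,ds=\int\Phi\,dT_0 .
\end{equation}
If $v^\eps$ is the component of $X^\eps$ orthogonal to the plane of $\xi$, then $(V_{T_t^\eps},T_t^\eps,v^\eps)$ is an $\eps$-solution.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the open set of maps $h\in\id+C_b^1$ with $\inf\det Dh>0$. For $h\in\mathcal D$ define the varifold $W_h$ by $\int\varphi\,dW_h=\int h^*\varphi\,dT_0$. Since $H^k\subset C_b^2$, the bilinear form and the linear functional in \eqref{reg}, with $W=W_h$, are locally Lipschitz functions of $h$ in operator norm. Hence $h\mapsto X_\eps[W_h]$ is locally Lipschitz from $\mathcal D$ to $H^k$, and $h\mapsto X_\eps[W_h]\circ h$ is locally Lipschitz from $\mathcal D$ to $C_b^1$. The Picard--Lindel\"of theorem gives a local solution $h_t$.

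This solution is the flow of the vector field $X^\eps_t$, so it consists of diffeomorphisms and $W_{h_t}=V_{T^\eps_t}$. We have $\frac d{dt}\int\Phi\,dT^\eps_t=\int L_{X_t^\eps}\Phi\,dT^\eps_t$, and \eqref{reg} with $Y=X_t^\eps$ gives \eqref{regenergy}. It follows that $\int\|X_t^\eps\|_{C^2_b}\,dt$ is finite on bounded time intervals. Thus $h_t-\id$, $Dh_t$ and $(Dh_t)^{-1}$ remain bounded on such intervals, $h_t$ has a limit in $\mathcal D$ at any finite endpoint, and the solution is global.

Condition (i) of Definition \ref{defweak} is immediate. Condition (ii) follows from $\frac d{dt}T^\eps_t(\alpha)=T^\eps_t(\del_t\alpha+L_{X^\eps_t}\alpha)$ and $\del T^\eps_t=0$. For (iii), \eqref{reg} gives, for each test field $Y$,
\begin{align*}
-\int\Big(L_Y\Phi+\tfrac12|Y|_A^2\Big)\,dT_t^\eps
&=\int\Big(AX_t^\eps\cdot Y-\tfrac12|Y|_A^2\Big)\,dT_t^\eps+\eps(X_t^\eps,Y)_{H^k}\\
&\le\tfrac12\int|X_t^\eps|_A^2\,dT_t^\eps+\eps\|X_t^\eps\|_{H^k}^2+\eps\|Y\|_{H^k}^2 .
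\end{align*}
Integrate in time, and use \eqref{regenergy} and $|v^\eps|_A=|X^\eps|_A$.
\end{proof}

\subsection{Existence of weak solutions}

\begin{lemma}\label{lemlimit}
Let $\eps_j\to0$. Let $T_0^j$ be cycles converging weakly to a cycle $T_0$, with
$$
\int\Phi\,dT_0^j\le\Lambda\le\int\Phi\,dT_0 .
$$
Let $T^j_t$ be the regularized flow with parameter $\eps_j$ and initial datum $T_0^j$. Along a subsequence, $T_t^j\to T_t$ weakly for every $t$, where $(V_t,T_t,v)$ is a weak solution with initial datum $T_0$. Moreover
\begin{gather}
\int_0^\infty\!\!\int\big(Av\cdot Y+L_Y\Phi\big)\,dV_t\,dt=0\qquad\text{for all }Y\in C_c^\infty([0,\infty)\times\R^n;\R^n),\label{motion}\\
\int\Phi\,dV_t+\int_0^t\!\!\int|v|_A^2\,dV_s\,ds\le\Lambda\qquad\text{for a.e. }t.\label{fullenergy}
\end{gather}
\end{lemma}

\begin{proof}
Let $X^j$ and $v^j$ be the velocities of the $j$-th flow. By \eqref{regenergy}, the masses of $T_t^j$ and the $L^2$ norms of $v^j$ are uniformly bounded. Along a subsequence, as Radon measures on $[0,\infty)\times\R^n\times\G$,
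$$
dV_{T_t^j}\,dt\ \overset{*}{\rightharpoonup}\ dV_t\,dt,\qquad v^j\,dV_{T_t^j}\,dt\ \overset{*}{\rightharpoonup}\ v\,dV_t\,dt ,
$$
with $v\in L^2(dV_t\,dt)$. This is the usual compactness of measure-function pairs \cite{Hut86}. Orthogonality of $v^j$ to the plane of $\xi$ is a linear condition with continuous coefficients, so it passes to $v$.

By \eqref{transport}, the functions $t\mapsto T_t^j(\alpha)$ are equicontinuous for each test form $\alpha$. Along a further subsequence, $T^j_t\to T_t$ weakly for all $t$. Then $[V_t]=T_t$ for a.e. $t$, and \eqref{transport} passes to the limit.

By \eqref{regenergy}, $\eps_j\int(X^j_t,Y)_{H^k}\,dt=O(\sqrt{\eps_j})$. Hence \eqref{reg} gives \eqref{motion}. The integral of $|v|_A^2=\sup_Y(2Av\cdot Y-|Y|_A^2)$ and the integral of $\Phi$ are lower semicontinuous under the above convergence. Integrating \eqref{regenergy} against nonnegative test functions of $t$ and passing to the limit, we obtain \eqref{fullenergy}. By approximation, \eqref{motion} also holds with the time integral restricted to $(0,t)$. Together with \eqref{fullenergy} and $Av\cdot Y-\frac12|Y|_A^2\le\frac12|v|_A^2$, this implies \eqref{dissip} with $\eps=0$.

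It remains to check admissibility. For nonnegative $\varphi\in C_c(\R^n\times\G)$ and every bounded interval $I$, Fatou's lemma gives
$$
\int_I\liminf_{j\to\infty}\Big(\int\varphi\,dT_t^j\Big)\,dt\le\int_I\int\varphi\,dV_t\,dt .
$$
Therefore $\liminf_j\int\varphi\,dT_t^j\le\int\varphi\,dV_t$ for a.e. $t$. Using a countable uniformly dense family of functions $\varphi$ and the mass bounds, we can choose the exceptional set independently of $\varphi$. Since $T_t^j\to[V_t]$, the varifold $V_t$ is admissible for a.e. $t$.
\end{proof}

\begin{theorem}\label{existence}
Assume \eqref{h0}. Every cycle $T_0$ is the initial datum of a global weak solution, which also satisfies \eqref{motion} and \eqref{fullenergy} with $\Lambda=\int\Phi\,dT_0$. If \eqref{h1} holds and $T_0=\Sigma_0$ for a classical solution $\Sigma_t$, $0\le t\le t_*$, then for all small $\eps$ the regularized flows satisfy
$$
\operatorname*{ess\,sup}_{0<t<t_*}\int e\,dT_t^\eps\le C\eps,\qquad
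\sup_{0\le t\le t_*}\FF(T_t^\eps-\Sigma_t)\le C\sqrt\eps .
$$
\end{theorem}

\begin{proof}
Apply Lemma \ref{lemlimit} with $T_0^j=T_0$. The estimates follow from Lemma \ref{lemreg} and Theorem \ref{main} with $\Delta=\eps$.
\end{proof}

\subsection{Necessity of the minimality of flat discs}

We close by showing that the sign condition in \eqref{h1} cannot be dropped.

\begin{theorem}\label{necessity}
Assume \eqref{h0}, and let $\Sigma_t$ be a classical solution. Suppose that there are a point $a\in\Sigma_0$, a flat disc $D$ oriented by $\tau(a)$, and a compactly supported integer rectifiable current $R$ such that
$$
\del R=\del D,\qquad\int\Phi(a,\xi)\,dR<\int\Phi(a,\xi)\,dD .
$$
Then there is a weak solution with initial datum $\Sigma_0$ such that $V_t\ne V_{\Sigma_t}$ for a.e. sufficiently small $t$.
\end{theorem}

\begin{proof}
Use the chart \eqref{chart} at $a$, and translate $D$ and $R$ so that $D\subset\R^m\times\{0\}$. As $(y,z)\to0$, $\Psi^*\Phi(y,z,\cdot)$ converges to $\Phi(a,\cdot)$ uniformly on $\G$. Hence there are $\ell,\eta>0$ such that
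$$
\int\Psi^*\Phi\,dR'\le\int\Psi^*\Phi\,dD'-\eta\,\M(D')
$$
whenever $(R',D')$ is a translated and dilated copy of $(R,D)$ supported in the ball of radius $2\ell$ about the origin.

For each large $j$, choose finitely many disjoint discs $D_i$ of radius at most $1/j$ in $\{|y|<\ell\}\times\{0\}$ that cover half of its measure. Let $R_i$ be the corresponding copies of $R$, and put
$$
T_0^j=\Sigma_0+\sum_i\Psi_\#(R_i-D_i).
$$
The cycles $R_i-D_i$ have diameter $O(1/j)$ and bounded total mass, and they annihilate constant forms. Therefore $T_0^j\to\Sigma_0$ weakly. By \eqref{subadd},
$$
\int\Phi\,dT_0^j\le\Lambda:=\int\Phi\,d\Sigma_0-\tfrac12\eta\,b_m\ell^m .
$$
Lemma \ref{lemlimit} gives a weak solution with initial datum $\Sigma_0$ and $\int\Phi\,dV_t\le\Lambda$ for a.e. $t$. On the other hand, $\int\Phi\,d\Sigma_t>\Lambda$ for small $t$.
\end{proof}

\end{document}
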